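\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{remark}[theo]{Remark}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}

\begin{document}
\title{\textsc{Size exponent and large deviations for random walks with long-range self-repulsion}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X_1,\dots,X_n$ be an isotropic random walk in $\R^d$, weighted by $\exp(-\sum_{i<j}V(X_i-X_j))$, where the repulsive potential $V$ decays like $|x|^{-s}$. This is the long-range counterpart of the polymer measure built on the self-intersection local time. We prove that the walk has size $n^{2/s+o(1)}$ when $2\le s\le 4$ and $s<d-1$, whatever the strength of the repulsion. For the Coulomb potential this is the prediction made by Pfeuty, Velasco and de Gennes in 1977; in dimension five the exponent is $2/3$. The lower bound holds for all $2\le s\le d$, and so also in dimension three. We also find the exponents of the upper and lower large deviations of the size, and we show that the partition function is exponential in $n$ up to a factor $\exp(n^{o(1)})$.
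\end{abstract}

\section{Introduction}

Let $d\ge2$, and let $X_1=0$, $X_{i+1}=X_i+\xi_i$ be a random walk in $\R^d$, with law $P$ and expectation $E$. The steps are independent copies of a vector $\xi$ which is not almost surely zero, has a finite exponential moment, and has a law invariant under the orthogonal group. Gaussian steps and uniform steps of length one are the usual examples. We call $X=(X_1,\dots,X_n)$ a \emph{chain} and its points \emph{monomers}. Given a potential $V\ge0$, the polymer measure $Q_n$ is defined by
\begin{equation}\label{model}
H_n=\sum_{1\le i<j\le n}V(X_i-X_j),\qquad Z_n=E[e^{-H_n}],\qquad dQ_n=Z_n^{-1}e^{-H_n}\,dP .
\end{equation}
We study the diameter $R_n=\max_{i,j}|X_i-X_j|$ and the end-to-end vector $D_n=X_n-X_1$.

For a lattice walk and $V=2\beta\mathbf 1_{\{0\}}$, one has $H_n=\beta(I_n-n)$, where $I_n$ is the two-fold self-intersection local time (SILT). A main reason for studying the SILT is to learn how far such a polymer folds or unfolds. The attractive sign is governed by the upper deviations of $I_n$. These were obtained by Laurent \cite{Laurent} in subcritical dimensions, after work of Castell \cite{Castell}, of Becker and K\"onig \cite{BK} and of others; see \cite{Chen}, and see \cite{CR} for the kernels $|x|^{-s}$. For the repulsive sign the central problem is to find the \emph{size exponent}, that is, the number $\nu$ such that $R_n=n^{\nu+o(1)}$. We treat this problem for potentials which decay like $|x|^{-s}$. The case $s=d-2$ describes a chain of equal electric charges, or polyelectrolyte.

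A short argument suggests the answer. The two halves of a chain of size $R$ have a mutual energy of order $g=n^2/R^s$, and turning one half about the midpoint costs almost no entropy. If $g\gg1$, the halves line up. Doubling $n$ then doubles $R$ and multiplies $g$ by $2^{2-s}$. If $g\ll1$, the halves point in independent directions. Doubling $n$ then multiplies $R$ by $\sqrt2$ and $g$ by $2^{2-s/2}$. This leads to three cases.
\begin{enumerate}
\item If $s\le2$, a large $g$ stays large. The chain is a rod and $\nu=1$.
\item If $2<s<4$, then $g$ is pushed back to order one from both sides, and $\nu=2/s$.
\item If $s\ge4$, a small $g$ stays small, and $\nu=1/2$.
\end{enumerate}
The value $2/s$ was predicted for the Coulomb potential by Pfeuty, Velasco and de Gennes \cite{PVG}, from a renormalisation group computation. For general $s$ it was obtained from a variational approximation by Bouchaud, M\'ezard, Parisi and Yedidia \cite{BMPY}, and studied numerically in \cite{MP}. Flory's argument, which balances $n^2/R^s$ against $R^2/n$, gives the different value $3/(s+2)$.

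Most rigorous work concerns short-range repulsion. The walk is ballistic in dimension one \cite{GH}. For $d\ge5$ the lace expansion gives diffusive behaviour, both for weak repulsion \cite{BS} and for the self-avoiding walk \cite{HS}. For $d=4$ and weak repulsion, the logarithmic correction to the susceptibility was found in \cite{BBS}. In dimension three the self-avoiding walk is known to be sub-ballistic \cite{DH,APPP}. Comparisons of energy and entropy, such as those of Mueller and Neuman \cite{MN}, bound the size of strongly stretched objects. Schmidt and Sellke \cite{SS} prove anti-confinement estimates for a class of repulsions which decay with the time separation. To our knowledge, no size exponent strictly between $1/2$ and $1$ has been established for a model of the form (\ref{model}).

\paragraph{Main results.}
We assume throughout that $V(x)=v(|x|)$, where $v$ is non-increasing and $C^1$ on $(0,\infty)$ and $v(0)=v(0+)$, and that for some $s>1$ and $r_0\ge0$,
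\begin{gather}
c\,(r_0+r)^{-s}\le v(r)\le C(r_0+r)^{-s},\qquad |v'(r)|\le C(r_0+r)^{-s-1},\label{A1}\\
E[V(x+\xi)]\le C(1+|x|)^{-s}.\label{A2}
\end{gather}
Here and below $c,C$ are positive constants which do not depend on the number of monomers. If $r_0>0$, then (\ref{A2}) follows from (\ref{A1}). The potential $V(x)=\beta|x|^{-s}$ is allowed for every $\beta>0$ if the steps are Gaussian and $s<d$, or if they have length one and $s<d-1$. One may add to $V$ any smooth, radially non-increasing potential with compact support, that is, any positive multiple of a smoothed SILT.

An event holds \emph{with overwhelming probability} (w.o.p.) if, for some $\delta>0$, its complement has $Q_n$-probability at most $\exp(-n^\delta)$ for all large $n$.

\begin{theo}\label{size}
Let $\eps>0$.
\begin{enumerate}
\item[(a)] If $1<s\le d$, then $R_n\ge n^{\min(1,2/s)-\eps}$ w.o.p.
\item[(b)] If $2\le s<d-1$, then $R_n\le n^{\max(1/2,2/s)+\eps}$ w.o.p.
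\item[(c)] If $2\le s\le4$ and $s<d-1$, then $\log R_n/\log n$ and $\log|D_n|/\log n$ converge to $2/s$ in $Q_n$-probability, and
$$Q_n\big[|D_n|^2\big]=n^{4/s+o(1)} .$$
\end{enumerate}
\end{theo}

\begin{coro}\label{coulomb}
Let $d\ge4$, let the steps be standard Gaussian, and let $V(x)=\beta|x|^{2-d}$ with $\beta>0$. Then $\log R_n/\log n$ and $\log|D_n|/\log n$ converge in $Q_n$-probability to
$$\nu=\max\Big(\frac2{d-2},\frac12\Big),$$
and $Q_n[|D_n|^2]=n^{2\nu+o(1)}$.
\end{coro}

The next theorem gives the cost of folding or stretching the polymer.

\begin{theo}\label{LD}
Let $2<s\le4$, $s<d-1$ and $\nu=2/s$. Then
\begin{align*}
Q_n(R_n\le n^a)&=\exp\big(-n^{2-sa+o(1)}\big)&&\text{for }0<a<\nu,\\
Q_n(R_n\ge n^a)&=\exp\big(-n^{\frac{a-\nu}{1-\nu}+o(1)}\big)&&\text{for }\nu<a<1 .
\end{align*}
\end{theo}

The second formula is the relation between the tail and the size exponent proposed by Fisher \cite{Fisher} and Pincus \cite{Pincus}.

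\begin{remark} What is left open.\\
In dimension three and for $2<s\le3$, we prove the lower bound $n^{2/s-o(1)}$ but not the matching upper bound. Our proof of the upper bound needs $|x|^{-s}$ to be integrable on a sphere through the origin, which is the condition $s<d-1$. We obtain no result for the lattice SILT itself, since the proofs use the tail of $V$ and the invariance under rotations.
\end{remark}

\paragraph{Sketch of proof.}
Since $V\ge0$, we have $Z_{n+m}\le Z_nZ_m$. Forcing the first coordinate of every step to exceed a small constant gives $Z_n\ge e^{-Cn}$, because $s>1$. Hence $f=-\lim n^{-1}\log Z_n$ exists and is finite, and
$$L_n:=\log Z_n+fn\quad\text{satisfies}\quad 0\le L_n\le fn,\qquad L_n=o(n).$$
We write $L^*_n=\max_{m\le n}L_m$. This number bounds the cost of cutting a chain into independent pieces. It also bounds the mutual energy of the two halves, so the lower bound on $R_n$ (Section 3) follows from the next estimate.

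\begin{prop}\label{partition}
If $1<s\le d$, then $L^*_n\le n^{\max(2-s,0)+o(1)}$.
\end{prop}

We prove it by improving any polynomial bound on $L_n$. Reflecting the end of a chain in a supporting hyperplane does not raise the energy. This is the unfolding of Hammersley and Welsh \cite{HW}. We repeat it in varying directions, as in the Erd\H os--Nagy theorem on polygons \cite{Nagy}. After few reflections the chain is thin, and the repulsion forces a thin chain to be long. We then use these long chains as spacers, to glue typical chains together at a low cost.

For the upper bound (Section 2) we cut the chain into beads of size slightly larger than $n^{2/s}$, and we resample the rotations at the joints between beads, as in the pivot algorithm \cite{MS}. Beads which are not neighbours hardly interact. Neighbours have a mutual energy $n^{o(1)}$, which bounds the density of the rotation at a joint only by $\exp(n^{o(1)})$. That would allow the joints to be rigid. The following proposition gives a bound which is polynomial in the energy. We write $dO$ for the Haar probability measure on $SO(d)$ and $I$ for the identity.

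\begin{prop}\label{joint}
Let $s<d-1$. There are constants $B,C>0$, depending only on $d$ and $V$, with the following property. Let $(x_i)$ and $(y_j)$ be finite families in $\R^d$, let $J(O)=\sum_{i,j}V(x_i-Oy_j)$, and assume that $J(I)<\infty$. Then
$$\sup_{O\in SO(d)}e^{-J(O)}\le C\,(1+J(I))^B\int e^{-J(O)}\,dO .$$
\end{prop}

It follows that the beads perform a diffusive walk, and this improves any upper bound on the size exponent which exceeds $\max(1/2,2/s)$. Theorem \ref{LD} is deduced in Section 4. The two propositions are proved in Section 5.

\section{Proof of the upper bound of Theorem \ref{size}}

We first collect some tools which do not depend on Propositions \ref{partition} and \ref{joint}. Let
$$d\mu_n=e^{fn-H_n}\,dP .$$
This measure has mass $e^{L_n}\ge1$, so $Q_n\le\mu_n$. Cut a chain into consecutive blocks of $n_1,\dots,n_k$ monomers. The chain is described by these blocks, each translated to start at the origin, and by the $k-1$ steps which join them. We call these steps \emph{links}. If $U\ge0$ is the energy of the pairs of monomers lying in different blocks, then
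\begin{equation}\label{cut}
\mu_n=e^{-U}\cdot\mu_{n_1}\otimes\dots\otimes\mu_{n_k}\otimes(\text{law of }\xi)^{\otimes(k-1)} .
\end{equation}
Upper bounds follow by dropping $U$. For lower bounds, let $\mathcal E$ be an event of mass $w$ under the product measure in (\ref{cut}). Let $\bar U$ be the mean of $U$ under this product measure, restricted to $\mathcal E$ and normalised. Jensen's inequality gives
\begin{equation}\label{glue}
\mu_n(\mathcal E)\ge w\,e^{-\bar U}.
\end{equation}
Finally, for a chain $X$ we put
$$W=W(X)=\max_{k}\sum_{i\le k<j}V(X_i-X_j).$$

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(i)] For $\lambda>0$,
$$\mu_n(W\ge\lambda)\le ne^{2L_n^*-\lambda},\qquad \mu_n\big(\max_i|\xi_i|\ge\lambda\big)\le Cne^{2L_n^*-c\lambda}.$$
\item[(ii)] For every chain, every $x\in\R^d$ and every $r\ge1$,
\begin{align*}
\#\{i:|X_i-x|\le r\}&\le C(1+W)^{1/2}r^{s/2},\\
\sum_i(r+|X_i-x|)^{-s}&\le C(1+W)^{1/2}r^{-s/2}.
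\end{align*}
\item[(iii)] The Haar measure of $\{O:|x-Oy|\le t\}$ is at most $C(t/(|x|+|y|))^{d-1}$. If $s<d-1$, then for $r\ge0$,
$$\int(r+|x-Oy|)^{-s}\,dO\le C(r+|x|+|y|)^{-s}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Apply (\ref{cut}) with two blocks, and sum over the position of the cut.

(ii) Suppose that the ball contains $N$ monomers. Choose $k$ so that $\lfloor N/2\rfloor$ of them have an index at most $k$. Then $W\ge c\lfloor N^2/4\rfloor r^{-s}$, which is the first bound. The second follows by summing over the balls of radii $2^lr$, $l\ge0$.

(iii) As $|x-Oy|=|O^{-1}x-y|$, we may assume that $|y|\ge|x|$. The first bound holds because $Oy$ is uniform on the sphere of radius $|y|$. Integrating it gives $\int|x-Oy|^{-s}dO\le C(|x|+|y|)^{-s}$, and the integrand in the statement is also at most $r^{-s}$.
\end{proof}

In the rest of this section $2\le s<d-1$. Thus $L_n^*\le n^{o(1)}$, by Proposition \ref{partition}. Call $b>0$ \emph{admissible} if $|D_n|\le n^b$ w.o.p. Lemma \ref{basic}(i) shows that $b=2$ is admissible.

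\subsection{Step 1: a bound on all subchains}

\begin{lemma}\label{good}
Let $b$ be admissible and $\eps>0$. Then w.o.p.,
\begin{equation}\label{goodeq}
W\le n^\eps\qquad\text{and}\qquad |X_j-X_i|\le n^\eps(j-i)^b\quad\text{for all }i<j .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(i), w.o.p.\ $W\le n^\eps$ and all steps are shorter than $n^{\eps/2}$. This settles the pairs with $j-i\le n^{\eps/2}$. For any other pair put $l=j-i+1$, and cut out the block $X_i,\dots,X_j$. By (\ref{cut}), for some $\delta>0$,
$$Q_n(|X_j-X_i|>l^b)\le e^{3L_n^*}\,Q_l(|D_l|>l^b)\le\exp(3L_n^*-n^{\eps\delta/2}).$$
A union bound over $i$ and $j$ ends the proof.
\end{proof}

\subsection{Step 2: comparison with a chain with independent joints}

Fix an admissible $b>2/s$ and $\eps>0$. With $B$ as in Proposition \ref{joint}, put
$$\Gamma=n^{(B+1)\eps},\qquad\rho=\Gamma n^{2/s}.$$
Let $\tau_0=1$ and
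\begin{equation}\label{tau}
\tau_k=\min\{i>\tau_{k-1}:\ |X_i-X_{\tau_{k-1}}|\ge\rho\ \text{ or }\ i=n\}.
\end{equation}
Let $M$ be the index with $\tau_M=n$. The $k$-th \emph{bead} consists of the monomers $X_i$ with $\tau_{k-1}<i\le\tau_k$, and its steps are the corresponding $X_i-X_{i-1}$. We add $X_1$ to the first bead.

For $\mathbf O=(O_1,\dots,O_{M-1})\in SO(d)^{M-1}$, put $G_k=O_1\cdots O_{k-1}$, with $G_1=I$. Let $X^{\mathbf O}$ be the chain obtained by applying $G_k$ to the steps of the $k$-th bead, for every $k$. Let $q_X$ be the probability measure on $SO(d)^{M-1}$ whose density with respect to Haar measure is proportional to $\exp(-H_n(X^{\mathbf O}))$. Then for every event $\mathcal E$,
\begin{equation}\label{resample}
Q_n(\mathcal E)=\int q_X(X^{\mathbf O}\in\mathcal E)\,Q_n(dX).
\end{equation}
Indeed, the map $\mathbf O\mapsto(G_2,\dots,G_M)$ preserves Haar measure. Rotating the beads does not change the times $\tau_k$. So on each set where these times take given values, the variables $(G_2,\dots,G_M)$ define an action of a compact group which preserves $P$. Formula (\ref{resample}) is the disintegration of $Q_n$ along the orbits.

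We split the energy as
$$H_n(X^{\mathbf O})=\text{const}+\sum_{k=1}^{M-1}J_k(O_k)+F(\mathbf O).$$
The constant is the energy inside the beads, $F\ge0$ is the energy between beads which are not neighbours, and
$$J_k(O)=\sum_{i\in\text{bead }k}\ \sum_{j\in\text{bead }k+1}V\big((X_i-X_{\tau_k})-O(X_j-X_{\tau_k})\big).$$
Let $\pi_X$ be the law under which the $O_k$ are independent, with densities proportional to $e^{-J_k}$.

\begin{lemma}\label{compare}
If $n$ is large and $X$ satisfies (\ref{goodeq}), then each $O_k$ has density at most $\Gamma$ under $\pi_X$, and $q_X\le e\,\pi_X$.
\end{lemma}

\begin{proof}
The first claim follows from Proposition \ref{joint}, since $J_k(I)\le W\le n^\eps$.

Let $i$ belong to bead $k$, and let $j$ belong to a bead of rank at least $k+2$. Then bead $k+1$ is not the last one, so $X^{\mathbf O}_{\tau_k}$ and $X^{\mathbf O}_{\tau_{k+1}}$ are at distance at least $\rho$. Therefore
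$$V(X_i^{\mathbf O}-X_j^{\mathbf O})\le\sum_{p\in\{k,k+1\}}V(X_i^{\mathbf O}-X_j^{\mathbf O})\,\mathbf 1\{|X^{\mathbf O}_i-X^{\mathbf O}_{\tau_p}|\ge\rho/2\}.$$
For each of these two values of $p$, write $X_i^{\mathbf O}-X^{\mathbf O}_{\tau_p}=G_px$ and $X_j^{\mathbf O}-X^{\mathbf O}_{\tau_p}=G_pO_py$. The vectors $x$ and $y$ do not depend on $O_p$, and the term of index $p$ equals $V(x-O_py)\mathbf 1\{|x|\ge\rho/2\}$. By Lemma \ref{basic}(iii), its mean over $O_p$ is at most $C\Gamma\rho^{-s}$. Hence
$$\pi_X[F]\le C\Gamma n^2\rho^{-s}=C\Gamma^{1-s}\le1 .$$
By Jensen's inequality, $dq_X/d\pi_X=e^{-F}/\pi_X[e^{-F}]\le e$.
\end{proof}

\subsection{Step 3: the chain with independent joints is diffusive}

\begin{lemma}\label{azuma}
If $n$ is large and $X$ satisfies (\ref{goodeq}), then
$$\pi_X\big(|D_n(X^{\mathbf O})|\ge n^\eps\,\Gamma\rho\sqrt M\big)\le C\exp(-cn^{2\eps}).$$
\end{lemma}

\begin{proof}
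For unit vectors $u,u'$ and $0<t\le1$, the density bound gives
$$\pi_X(u'\cdot O_ku\ge1-t)\le C\Gamma t^{(d-1)/2}\le C\Gamma t .$$
Taking $t=1/(2C\Gamma)$, we see that the mean matrix $\bar O_k=\pi_X[O_k]$ has operator norm at most $1-c/\Gamma$.

We have $D_n(X^{\mathbf O})=\sum_{k=1}^MG_ku_k$, where $u_k=X_{\tau_k}-X_{\tau_{k-1}}$ and $|u_k|\le\rho+n^\eps\le2\rho$. The mean of this sum has norm at most $C\Gamma\rho$. Reveal $O_1,O_2,\dots$ in turn. The $p$-th increment of the resulting martingale is
$$G_p(O_p-\bar O_p)\sum_{k>p}\bar O_{p+1}\cdots\bar O_{k-1}u_k ,$$
whose norm is also at most $C\Gamma\rho$. Apply Azuma's inequality to each coordinate.
\end{proof}

\subsection{End of proof of the upper bound in Theorem \ref{size}}

If $X$ satisfies (\ref{goodeq}), then $(\tau_k-\tau_{k-1})^b\ge\rho n^{-\eps}\ge n^{2/s}$ for every $k<M$. So $M\le2n^{1-2/(sb)}$. By (\ref{resample}) and Lemmas \ref{good}, \ref{compare} and \ref{azuma}, w.o.p.
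$$|D_n|\le2n^{\Phi(b)+(2B+3)\eps},\qquad\text{where }\ \Phi(b)=\frac2s+\frac12-\frac1{sb}.$$
Since $\eps$ is arbitrary, every number larger than $\Phi(b)$ is admissible. The function $\Phi$ is continuous, and
$$b-\Phi(b)=\Big(b-\frac2s\Big)\Big(1-\frac1{2b}\Big)$$
is positive for $b>\max(1/2,2/s)$. Hence the infimum of the admissible numbers is at most $\max(1/2,2/s)$. Lemma \ref{good} now gives Theorem \ref{size}(b). \qed

\section{Proof of the lower bound of Theorem \ref{size}}

\begin{proof}[Proof of (a)]
By Proposition \ref{partition} and Lemma \ref{basic}(i), w.o.p.\ $W\le n^{\max(2-s,0)+\eps}$. Lemma \ref{basic}(ii), applied to a ball which contains the whole chain, gives
\begin{equation}\label{WR}
n^2\le C(1+W)(1+R_n)^s .
\end{equation}
Since $2-\max(2-s,0)=\min(s,2)$ and $s>1$, the result follows.
\end{proof}

\begin{proof}[Proof of (c)]
The statement on $R_n$ follows from (a) and (b), and $|D_n|\le R_n$. We now bound $|D_n|$ from below. Let $\rho=n^{2/s-\eps}$ and let $\tau=\tau_1$ be as in (\ref{tau}). By (a) and Lemma \ref{basic}(i), w.o.p.
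$$|X_\tau|\ge\rho\qquad\text{and}\qquad W\le n^{\eps/(B+1)} .$$
Use (\ref{resample}) with a single joint, so that all steps after $\tau$ are turned by the same rotation $O$. For a chain with the two properties above, Proposition \ref{joint} shows that $O$ has density at most $n^\eps$. The new end-to-end vector is $X_\tau+O(X_n-X_\tau)$. By Lemma \ref{basic}(iii),
$$Q_n(|D_n|\le n^{-\eps}\rho)\le Cn^\eps n^{-(d-1)\eps}+o(1)\longrightarrow0 .$$
This proves the convergence in probability and the lower bound on $Q_n[|D_n|^2]$. Lemma \ref{basic}(i) gives $Q_n[|D_n|^4]\le Cn^8$. The upper bound on $Q_n[|D_n|^2]$ therefore follows from (b) and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coulomb}]
For $d=4,5,6$ this is Theorem \ref{size}(c). For $d\ge7$ the upper bounds follow from (b), as above. For the lower bounds, put $u=D_n/\sqrt{n-1}$. Under $P$ this is a standard Gaussian vector, independent of the centred steps $\xi_i-D_n/(n-1)$. Condition on these centred steps. Each difference $X_j-X_i$ is then a constant plus $(j-i)u/\sqrt{n-1}$, so $H_n=h(u)$ is a superharmonic function of $u$. By Jensen's inequality, $e^{-h(u_0)}$ is at most the mean of $e^{-h}$ over the unit ball centred at $u_0$. For $|u_0|\le1$, this mean is at most $C$ times the Gaussian integral of $e^{-h}$. Hence $Q_n(|u|\le t)\le Ct^d$ for $t\le1$, which suffices.
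\end{proof}

\section{Proof of Theorem \ref{LD}}

\paragraph{Upper bounds.}
Let $a<\nu$. If $R_n\le n^a$, then $W\ge cn^{2-sa}$ by (\ref{WR}). Lemma \ref{basic}(i) and Proposition \ref{partition} give the first upper bound.

Now let $\nu<b<a<1$. Put $m=n^{(1-a)/(1-b)}$, so that $n^a=(n/m)m^b$. Define the times $\tau_k$ and the number $M$ by (\ref{tau}), with $\rho=m^b/60$. Let $\Sigma$ be the total length of the steps longer than $\rho$. Then $R_n\le3\rho M+\Sigma$.

Choose $c_0>0$ with $E[e^{2c_0|\xi|}]<\infty$. We have $e^{c_0\Sigma}\le\prod_i(1+e^{c_0|\xi_i|}\mathbf 1\{|\xi_i|>\rho\})$. Expand this product, and in each term cut the chain at the selected steps. By (\ref{cut}),
$$\mu_n[e^{c_0\Sigma}]\le e^{L_n^*}\big(1+Ce^{L_n^*-c_0\rho}\big)^n\le2e^{L_n^*}.$$
So $Q_n(\Sigma\ge n^a/2)\le\exp(-cn^a)$.

If $R_n\ge n^a$ and $\Sigma<n^a/2$, then $M\ge10n/m$. At most $n/m$ beads have more than $m$ steps. Discard these and the last bead, and keep every second one of the others. We obtain $k=\lceil n/m\rceil$ disjoint subchains, each with at most $m+1$ monomers and diameter at least $\rho$. There is $\delta>0$ such that
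$$\mu_l(R_l\ge\rho)\le\exp(-n^\delta)\qquad\text{for all }l\le m+1 .$$
For $l\ge\rho^{1/2}$ this follows from Theorem \ref{size}(b). For $l<\rho^{1/2}$ some step must exceed $\rho^{1/2}$, and Lemma \ref{basic}(i) applies. By (\ref{cut}), the probability that such $k$ subchains exist is at most
$$n^{2k}e^{(k+1)L_n^*}\exp(-kn^\delta)\le e^{-k}.$$
Since $n/m=n^{(a-b)/(1-b)}\le n^a$, the second upper bound follows by letting $b\downarrow\nu$.

\paragraph{Lower bounds.}
Fix a small $\eps>0$ and $\theta\in(0,1)$. Let $k=\lfloor n^{1-\theta}\rfloor$ and $m=n/k$. Cut the chain into $k$ blocks of $\lfloor m\rfloor$ or $\lceil m\rceil$ monomers, and let $p_j$ be the position of the first monomer of block $j$. Let $\mathcal E$ be the following event.
\begin{itemize}
\item Each block, seen as a chain, has $W\le m^\eps$ and $m^{\nu-\eps}\le|D|\le R\le m^{\nu+\eps}$.
\item Each link has length at most $m^{\nu-\eps}/4$.
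\item The end-to-end vector of block $j$ makes an angle at most $\pi/3$ with a unit vector $e_j$, which will be chosen as a function of $p_j$.
\end{itemize}
The first condition is invariant under rotations. For each block it has mass at least $1/2$, by Theorem \ref{size} and Lemma \ref{basic}(i). The third condition keeps a fixed fraction of this mass, whatever $e_j$ is. So $\mathcal E$ has mass at least $c^k$ under the product measure in (\ref{cut}).

Restrict this product measure to $\mathcal E$ and normalise it. Given the chain up to the end of block $j-1$, the joint law of the next link and of block $j$ is at most $C$ times the product of the law of $\xi$ and a rotation invariant law. We use (\ref{A2}) and then Lemma \ref{basic}(iii). The mean energy between block $j$ and a given earlier block is at most $C$ times the mean of $\sum_{x,y}(1+|x|+|y|)^{-s}$. Here $x$ runs over the earlier block, seen from the end of block $j-1$, and $y$ runs over block $j$, seen from $p_j$. By Lemma \ref{basic}(ii), this sum is at most
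\begin{equation}\label{pair}
C\sum_{l\ge0}\min\big(m^\eps,m^22^{-ls}\big)\le Cm^{2\eps}.
\end{equation}

To fold the chain, let $e_j$ point from $p_j$ to the origin (any direction if $p_j=0$). If $|p_j|\ge2m^{\nu+\eps}$, the end-to-end vector $D$ of block $j$ satisfies $|p_j+D|\le|p_j|-|D|/4$, and so $|p_{j+1}|\le|p_j|$. Hence $R_n\le Cm^{\nu+\eps}$ on $\mathcal E$. Given $a<\nu$, take $\theta=a/(\nu+2\eps)$. Then (\ref{glue}) and (\ref{pair}) give
$$Q_n(R_n\le n^a)\ge\exp\big(-L_n-Ck^2m^{2\eps}\big).$$
As $\eps\to0$, $2(1-\theta)$ tends to $2-sa$. This proves the first lower bound.

To stretch the chain, take all the $e_j$ equal to a fixed vector $e$. Then $(p_{j+1}-p_j)\cdot e\ge m^{\nu-\eps}/4$, so $R_n\ge ckm^{\nu-\eps}$ on $\mathcal E$. Two blocks whose ranks differ by $l\ge16m^{2\eps}$ are at distance at least $lm^{\nu-\eps}/8$, and their mutual energy is at most $Cm^{s\eps}l^{-s}$. Using (\ref{pair}) for the other pairs, we get $\bar U\le Ckm^{4\eps}$. Given $a\in(\nu,1)$, take $\theta=(1-a)/(1-\nu+2\eps)$. Then
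$$Q_n(R_n\ge n^a)\ge\exp\big(-L_n-Ckm^{4\eps}\big),$$
and $1-\theta$ tends to $(a-\nu)/(1-\nu)$ as $\eps\to0$. \qed

\section{Proof of Propositions \ref{partition} and \ref{joint}}

From the previous sections we use only (\ref{cut}), (\ref{glue}) and Lemma \ref{basic}.

\paragraph{Proof of Proposition \ref{partition}.}
Suppose that
\begin{equation}\label{hyp}
\max(2-s,0)<\gamma\le1\qquad\text{and}\qquad L_m\le Cm^\gamma\ \text{ for all }m .
\end{equation}
This is true for $\gamma=1$. Define
$$\sigma=\frac{2-\gamma}s,\qquad\alpha=\frac\gamma{3s},\qquad\eta=\frac{\alpha(s+\gamma-2)}{2s},\qquad q=\frac{\sigma+\eta/2}{\sigma+\eta}.$$
Then $\alpha\le\sigma$, $2\alpha<\gamma$, $0<s\eta\le\gamma/6$ and $q<1$. We shall prove that for large $n$,
\begin{equation}\label{improve}
L_n\le Cn^{q\gamma}+Cn^{\gamma-s\eta/4}\log n .
\end{equation}
Both exponents are continuous in $\gamma$ and strictly smaller than $\gamma$. So the infimum of the numbers $\gamma$ which satisfy (\ref{hyp}) is $\max(2-s,0)$, and this is the proposition. We begin by constructing the spacers.

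\begin{lemma}\label{spacer}
Assume (\ref{hyp}). There is a constant $C_1$ such that, for every large $m$, one can find $\Lambda(m)\in[m^{\sigma+\eta},m^3]$ for which the event
$$S_m=\{W\le C_1m^\gamma,\ \ \Lambda(m)\le|D_m|\le2\Lambda(m)\}$$
satisfies $\mu_m(S_m)\ge\exp(-m^\gamma)$.
\end{lemma}

\begin{proof}
Let $A=\lceil m^\alpha\rceil$. For a chain, let $h$ be the largest distance from a monomer to the segment $[X_1,X_m]$. Call the chain \emph{thin} if $h\le\max(1,|D_m|/A)$.

\emph{Unfolding.} Fix a $1/(4A)$-net of the unit sphere with at most $CA^{d-1}$ points. A \emph{move} is given by a vector $e$ of the net and an index $p$. It reflects $X_p,\dots,X_m$ in the hyperplane through $X_p$ orthogonal to $e$. A fixed move preserves $P$ and the lengths of the steps. Suppose that $p$ maximises $X_p\cdot e$, so that all the numbers $h_i=(X_p-X_i)\cdot e$ are non-negative. Then the move adds $4h_ih_j$ to $|X_i-X_j|^2$ for $i\le p\le j$, and it leaves the other distances unchanged. In particular it does not increase $H_m$.

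Consider a chain which is not thin. Let $X_i$ be at distance $h$ from the segment, let $y$ be the point of the segment closest to $X_i$, and let $e_0=(X_i-y)/h$. Every point $y'$ of the segment satisfies
$$(X_i-y')\cdot e_0\ge h,\qquad|X_i-y'|\le h+|D_m|\le2Ah .$$
Take $e$ in the net with $|e-e_0|\le1/(4A)$, and take $p$ maximising $X_p\cdot e$. Then $h_1,h_m\ge h/2$. After this move, the square of the end-to-end distance is at least
$$|D_m|^2+h^2\ge\max\big(1,(1+A^{-2})|D_m|^2\big).$$

By Lemma \ref{basic}(i), the chains whose steps are all shorter than $m^2$ have $\mu_m$-mass at least $1/2$. For such a chain, $|D_m|\le m^3$ after any number of moves. So the procedure above makes it thin after at most $CA^2\log m$ moves, without increasing its energy. There are at most $\exp(CA^2\log^2m)$ sequences of moves of at most this length. For each fixed sequence $T$, since $T$ preserves $P$,
$$\mu_m\big(X:\ H_m(TX)\le H_m(X),\ TX\in\mathcal T\big)\le\mu_m(\mathcal T),$$
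where $\mathcal T$ is the set of thin chains with $|D_m|\le m^3$. We sum over $T$ and use $2\alpha<\gamma$. For large $m$ this gives
\begin{equation}\label{thin}
\mu_m(\mathcal T)\ge\exp(-m^\gamma/2).
\end{equation}

\emph{Thin chains are long.} Let $r=m^{\sigma+\eta}/A$, which is at least $1$ for large $m$. A thin chain with $|D_m|\le m^{\sigma+\eta}$ is covered by $A$ balls of radius $2r$. By the Cauchy--Schwarz inequality, at least $m^2/A$ ordered pairs $(i,j)$ satisfy $|X_i-X_j|\le4r$. Cut the chain into $3A$ fixed blocks of at most $m/(2A)$ monomers each. At most $m^2/(2A)$ ordered pairs lie in a common block. So the energy between different blocks satisfies
$$U\ge c\,m^2A^{-1}r^{-s}=c\,m^{\gamma-s\eta}A^{s-1}\ge c\,m^{s\eta}\,A^{1-\gamma}m^\gamma ,$$
where we used $A^{s+\gamma-2}\ge m^{2s\eta}$. By (\ref{hyp}), the product measure in (\ref{cut}) has mass at most $\exp(CA^{1-\gamma}m^\gamma)$. Therefore, for large $m$,
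$$\mu_m\big(\mathcal T\cap\{|D_m|\le m^{\sigma+\eta}\}\big)\le\exp(-m^\gamma).$$

By Lemma \ref{basic}(i), we also have $\mu_m(W>C_1m^\gamma)\le\exp(-m^\gamma)$ if $C_1$ is large enough. Remove these two events from $\mathcal T$, and split what remains into $O(\log m)$ dyadic ranges of $|D_m|$. By (\ref{thin}), one of them has mass at least $\exp(-m^\gamma)$.
\end{proof}

We now glue many typical chains of $n$ monomers. The blocks are arranged so that any two of them, except those of the smallest size, are separated by spacers of the next smaller size.

\emph{The arrangement.} Fix an integer $K\ge1$ with $q^K\le\gamma/4$, and put $m_k=\lceil n^{q^k}\rceil$ for $0\le k\le K$. A block of \emph{level} $k$ has $m_k$ monomers. At level $0$ we restrict it to $\{W\le C_1n^\gamma\}$; this event has mass at least $e^{L_n}/2$, by Lemma \ref{basic}(i). At a level $k\ge1$ we restrict it to $S_{m_k}$. All these events are invariant under the orthogonal group. Put $\Lambda_k=\Lambda(m_k)$ for $1\le k\le K$, and $\Lambda_{K+1}=1$. For $k<K$ we have $\Lambda_{k+1}\ge c\,m_k^{\sigma+\eta/2}$. Together with the choice of $K$, this gives
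\begin{equation}\label{levels}
m_k\Lambda_{k+1}^{-s/2}\le Cn^{\gamma/2-s\eta/4}\qquad\text{for }0\le k\le K .
\end{equation}

Define words in the letters $1,\dots,K$ by
$$w_{K+1}=\text{the empty word},\qquad w_k=(w_{k+1}\,k)^5\,w_{k+1}.$$
In the periodic word $0\,w_1\,0\,w_1\cdots$, any two letters which are both at most $k$ have a complete copy of $w_{k+1}$ between them. This follows by induction on $k$. A \emph{period} is a sequence of blocks whose levels spell $0\,w_1$, each block being followed by a link. It has a bounded number of blocks, and $N\le Cn$ monomers.

Under the normalised product measure, the total displacement $T$ of a period is the sum of an isotropic vector of length at least $\Lambda_1$ and an independent symmetric vector. So the event that the first coordinate of $T$ is at least $\Lambda_1/2$ has probability at least $c$. We restrict each period to this event as well, and we call this the \emph{drift condition}. The restricted period has mass at least $\exp(L_n-Cn^{q\gamma})$. Put $p$ periods one after the other, and discard the last link. By (\ref{glue}),
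\begin{equation}\label{periods}
L_{pN}\ge p\,(L_n-Cn^{q\gamma})-\bar U .
\end{equation}

\emph{Smoothing by spacers.} The Fourier transform of the uniform law on the unit sphere is $O((1+|\zeta|)^{-(d-1)/2})$, and $5(d-1)/2>d$. So a sum of five independent isotropic vectors with lengths in $[\Lambda,2\Lambda]$ has a density bounded by $C\Lambda^{-d}$ and supported in the ball of radius $10\Lambda$. Let $Y_k$ be the sum of one link and of the end-to-end vectors of five blocks of level $k$, all independent. Let $Y_{K+1}$ be a single link. Since $s\le d$, (\ref{A2}) gives
\begin{equation}\label{smooth}
E[V(x+Y_k)]\le C\log n\,(\Lambda_k+|x|)^{-s}\qquad\text{for }1\le k\le K+1 .
\end{equation}

\emph{Blocks in the same period or in consecutive periods.} Take two such blocks, of levels $l\le k$. Dropping the drift condition in at most two periods multiplies our bound by a constant. The two blocks are separated by a link and by a copy of $w_{k+1}$. Hence their relative position contains a copy of $Y_{k+1}$ which is independent of all the other terms. We average over it by (\ref{smooth}). We then sum over the block of level $l$ by Lemma \ref{basic}(ii), and over the $m_k$ monomers of the other block. By (\ref{levels}), the mean mutual energy is at most
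$$C\log n\cdot m_k\,m_l^{\gamma/2}\,\Lambda_{k+1}^{-s/2}\le Cn^{\gamma-s\eta/4}\log n .$$
There are at most $Cp$ such pairs of blocks.

\emph{Distant periods.} Fix two ranks in $\{1,\dots,N\}$. Take the monomer of the first rank in some period, and the monomer of the second rank $t\ge2$ periods later. Their difference is $Y+T_1+\dots+T_{t-1}$. Here the $T_i$ are the displacements of the periods in between, and $Y$ is independent of them, with a law which does not depend on $t$. Drop the drift condition for $T_1$, and apply (\ref{smooth}) to a copy of $Y_1$ contained in $T_1$. The sum over $t$ of the mean energies is then at most
$$C\log n\ \sup_{x}\ E\sum_{t\ge2}\big(\Lambda_1+|x+T_2+\dots+T_{t-1}|\big)^{-s}\le C\Lambda_1^{-s}\log n .$$
The last inequality holds because $s>1$ and each of $T_2,T_3,\dots$ has first coordinate at least $\Lambda_1/2$. So distant periods contribute at most
$$CpN^2\Lambda_1^{-s}\log n\le Cp\,n^{\gamma-s\eta/2}\log n .$$

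Altogether, $\bar U\le Cp\,n^{\gamma-s\eta/4}\log n$. Divide (\ref{periods}) by $p$, and let $p\to\infty$ with $n$ fixed. Since $L_{pN}=o(p)$, we obtain (\ref{improve}). \qed

\paragraph{Proof of Proposition \ref{joint}.}
It is enough to prove that
\begin{equation}\label{atI}
e^{-J(I)}\le C(1+J(I))^B\int e^{-J(O)}\,dO .
\end{equation}
Indeed, this covers every $O$ with $J(O)\ge J(I)$. If $J(O)<J(I)$, we apply (\ref{atI}) to the families $(x_i)$ and $(Oy_j)$.

We look for a neighbourhood of $I$, not too small, on which the mean of $J$ is at most $J(I)+1$. It is found by a weighted sum over scales, in the spirit of Widman's hole-filling argument \cite{Widman}.

For $k\ge0$ let $\mathcal B_k=\{O\in SO(d):\|O-I\|\le2^{1-k}\}$, in operator norm, and let $\langle\cdot\rangle_k$ denote the mean over $\mathcal B_k$. The Haar measure of $\mathcal B_k$ is at least $c\,2^{-kd(d-1)/2}$. Let $y\ne0$. A coset of the stabiliser of $y$ meets $\mathcal B_k$ in a set of diameter at most $2^{2-k}$, whose relative measure in the coset is at most $C2^{-k(d-1)(d-2)/2}$. So, when $O$ is uniform on $\mathcal B_k$, the point $Oy$ has density at most $C2^{k(d-1)}$ with respect to the uniform law on its sphere.

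Fix one pair $(x,y)=(x_i,y_j)$, and put
$$V_0=V(x-y),\qquad\delta=r_0+|x-y|>0,\qquad t_k=2^{-k}|y|,$$
$$\Delta_k=\langle V(x-Oy)\rangle_k-V_0 .$$
If $y=0$ then $\Delta_k=0$ for all $k$, and (\ref{weighted}) below is trivial. Otherwise, by the density bound, the event $|x-Oy|\le t$ has probability at most $C(t/t_k)^{d-1}$ on $\mathcal B_k$. Since $s<d-1$, this gives
$$\langle V(x-Oy)\rangle_k\le Ct_k^{-s}\le CV_0(\delta/t_k)^s .$$
If $t_k\le\delta/4$, then $|Oy-y|\le2t_k\le\delta/2$ on $\mathcal B_k$, and the bound on $v'$ gives $\Delta_k\le CV_0t_k/\delta$. Combining these two estimates, we find a constant $C_2$ such that
$$\Delta_k\le C_2V_0\,t_k/\delta\quad\text{for all }k,\qquad\qquad\Delta_k\le-V_0/2\quad\text{if }t_k\ge C_2\delta .$$
Let $k_0$ be the smallest $k\ge0$ with $t_k<C_2\delta$, and let $C_3=\max(1,C_2^2)$. Then $\Delta_k\le-V_0/2$ for $k<k_0$, and $\Delta_k\le C_3V_02^{k_0-k}$ for $k\ge k_0$.

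Put $\lambda=1+1/(8C_3)$. We claim that for every integer $K\ge0$,
\begin{equation}\label{weighted}
\sum_{k=0}^K\lambda^k\Delta_k\le4C_3V_0 .
\end{equation}
If $K<k_0$, all the terms are negative. Otherwise, as $\lambda\le3/2$, the sum is at most
$$-\frac{V_0}2\,\frac{\lambda^{k_0}-1}{\lambda-1}+4C_3V_0\lambda^{k_0}=4C_3V_0 .$$

The constant $\lambda$ does not depend on the pair. Summing (\ref{weighted}) over all pairs gives
$$\sum_{k=0}^K\lambda^k\big(\langle J\rangle_k-J(I)\big)\le4C_3J(I).$$
Let $K$ be the smallest integer with $\lambda^K\ge1+4C_3J(I)$. Then $\langle J\rangle_k\le J(I)+1$ for some $k\le K$. By Jensen's inequality on $\mathcal B_k$,
$$\int e^{-J(O)}\,dO\ge c\,2^{-Kd(d-1)/2}\,e^{-J(I)-1}.$$
This is (\ref{atI}), with $B=d(d-1)\log2/(2\log\lambda)$. \qed

\end{document}
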